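\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{restatetheorem}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Stretched Chains and Weak $\eps$-Nets in Convex Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every finite planar point set in convex position has a weak $\eps$-net of size $O(1/\eps)$ with respect to convex sets. This is optimal. It removes the inverse Ackermann factor from the bound of Alon, Kaplan, Nivasch, Sharir, and Smorodinsky, and so closes the gap left open in their work. The proof uses the universality of stretched sequences to reduce an arbitrary convex set to one of three patterns, each of which can be pierced by linearly many points.
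\end{abstract}

\section{Introduction}

A \emph{weak $\eps$-net} for a finite set $P\subseteq\R^d$ is a set of points that meets every convex set containing at least $\eps|P|$ points of $P$. Alon, B\'ar\'any, F\"uredi, and Kleitman~\cite{abfk} proved that there is always such a net whose size depends only on $d$ and $\eps$. Their theorem is a key step in the proof of the $(p,q)$-theorem~\cite{ak}, and finding the optimal size is a central problem in combinatorial geometry. For arbitrary planar sets, Rubin~\cite{rubin} gave the upper bound $O(\eps^{-3/2-\delta})$ for every $\delta>0$, while Bukh, Matou\v{s}ek, and Nivasch~\cite{bmn} showed that $O(1/\eps)$ points do not always suffice. See~\cite{bbz} for recent work on lower bounds.

Sets in convex position are a basic test case, since every one of their subsets is cut out by a convex set. Chazelle, Edelsbrunner, Grigni, Guibas, Sharir, and Welzl~\cite{cegg} showed that such sets in the plane have nets whose size is within a polylogarithmic factor of $1/\eps$, and they reached $O(1/\eps)$ for the vertices of a regular polygon. Alon, Kaplan, Nivasch, Sharir, and Smorodinsky~\cite{aknss} improved the bound for convex position to $O(\eps^{-1}\alpha(\eps^{-1}))$, where $\alpha$ is the inverse Ackermann function. They left open whether the factor $\alpha$ is necessary. There was reason to suspect that it is: it is unavoidable in the combinatorial problem behind their construction, and it is unavoidable for points on a convex curve in $\R^3$~\cite{bmn}. We show that in the plane it can be removed.

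\begin{theorem}\label{thm:net}
For every $0<\eps\le1$, every finite set in convex position in $\R^2$ has a weak $\eps$-net of size $O(1/\eps)$.
\end{theorem}

The implied constant is absolute. The bound is optimal, because $r$ disjoint blocks of consecutive points have disjoint convex hulls. We will deduce Theorem~\ref{thm:net} from a statement about polygons.

\begin{theorem}\label{thm:polygon}
There is an absolute constant $k$ with the following property. For every convex polygon with $m$ edges, there is a set of $O(m)$ points that meets every convex set intersecting at least $k$ of the edges.
\end{theorem}

Our strategy comes from work of Frick and Jeffs~\cite{fj} on $d$-Tverberg complexes. They use a universality theorem of P\'or~\cite{por} to replace an arbitrary long point sequence by a stretched subsequence, on which intersections of convex hulls become combinatorial, and then they count the patterns that can occur. We cannot apply universality to $P$ itself, since this would discard almost all of $P$. We apply it instead to the $k$ points at which a given convex set meets the polygon. Since $k$ is a constant, the loss in Ramsey's theorem only affects the constant in our bound. Three patterns result.

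\begin{example}\label{ex:types}
Choose points on the graph of a convex function $g$, with positive and rapidly increasing first coordinates. Between two consecutive points, record the \emph{mass} $\int g''(t)\,dt$ and the \emph{moment} $\int t\,g''(t)\,dt$. For $g(t)=t^2$ both quantities grow along the sequence, and for $g(t)=1/t$ both shrink. For $g(t)=-\sqrt t$ the masses shrink while the moments grow.
\end{example}

The first two patterns are pierced by points attached to a tree of dyadic intervals (Section~\ref{sec:chains}). In the third pattern a suitable piercing point depends on two parameters, a moment to its left and a mass to its right, so there is no evident linear bound on the number of candidates. We give each convex set two such candidates, and show that one can always choose economically between them (Section~\ref{sec:net}).

\begin{remark}
The construction in~\cite{aknss} selects its points using only the cyclic order of $P$. Ours also depends on the distances and slopes along the polygon, which is why the lower bounds for stabbing interval chains proved in~\cite{aknss} do not apply to it.
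\end{remark}

\section{Background}

We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Three large absolute constants $M$, $D$, and $q$ will appear, and implied constants are independent of them until we count the points of our net. We write $A\ll B$ for $A\lesssim B/q$. A \emph{power of two} is a number $2^j$ with $j\in\mathbb Z$.

Until the end of Section~\ref{sec:net}, fix a convex piecewise linear function $g\colon\R\to\R$ whose set $B$ of breakpoints has at most $m$ elements. Let $g'$ be its right derivative, and let $\mu$ be the measure supported on $B$ with $\mu(x,t]=g'(t)-g'(x)$. Define the moment
\[
\Phi_x(t)=\int_{(x,t]}(\xi-x)\,d\mu(\xi),
\]
which is zero when $t\le x$.

An increasing sequence $x_1<\dots<x_n$ is \emph{$q$-expanding} if $x_l-x_j\ge q(x_j-x_i)$ whenever $i<j<l$. It is \emph{$q$-contracting} if $x_j-x_i\ge q(x_l-x_j)$ whenever $i<j<l$. Both properties pass to subsequences. The only case of universality that we need is due to Rosenthal~\cite{rosenthal} (see also~\cite{bm}), and is the base case of P\'or's theorem on vector sequences~\cite{por}.

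\begin{lemma}\label{lem:universal}
For all $n$ and $q$, every sufficiently long increasing sequence of real numbers has a subsequence of length $n$ that is $q$-expanding or $q$-contracting.
\end{lemma}
\begin{proof}
Color each triple $i<j<l$ according to whether $x_l-x_j\ge x_j-x_i$, and pass to a long monochromatic subsequence. In one color the distance from the first term at least doubles at each step. In the other, the distance to the last term at least halves. Now keep every $L$-th term, where $2^L\ge q+1$.
\end{proof}

A \emph{dyadic interval} has the form $I=[i2^j,(i+1)2^j)$ with $i,j\in\mathbb Z$. Write $|I|$ for its length and $\hat I$ for the dyadic interval of length $2|I|$ containing it. Set $e(I)=\sup I+|I|$, and call $Z(I)=(e(I),e(\hat I)]$ the \emph{zone} of $I$. For $a\in I$ and $t\in Z(I)$ we have
\begin{equation}\label{eq:dyadic}
|I|<e(I)-a\le2|I|\qquad\text{and}\qquad |I|<t-a\le4|I|.
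\end{equation}
The zones of the dyadic intervals containing $a$ partition $(a,\infty)$. We call their endpoints the \emph{grid points} of $a$. The distances from $a$ to two consecutive grid points differ by a factor of at most four. Finally, define the weights $w_0(I)=\mu(Z(I))$ and $w_1(I)=|I|\,\mu(Z(I))$. For $a\in I$, inequality (\ref{eq:dyadic}) gives
\begin{equation}\label{eq:weight}
w_1(I)\le\int_{Z(I)}(t-a)\,d\mu(t)\le4w_1(I).
\end{equation}

\subsection{Counting over all scales at once.}

Our linear bounds all come from one geometric series. Arguments of this kind, and Lemma~\ref{lem:scales} in particular, are familiar from compressed quadtrees and well-separated pair decompositions~\cite{ck}. In the lemmas below, the implied constant in the conclusion depends only on those in the hypotheses.

\begin{lemma}\label{lem:charge}
Let $b_1,\dots,b_N\ge0$ and $A\ge1$. Suppose that for every power of two $\gamma$ we have a number $n_\gamma\ge0$ with $\gamma n_\gamma\le A\sum_{i:\,b_i\le A\gamma}b_i$. Then $\sum_\gamma n_\gamma\le2A^2N$.
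\end{lemma}
\begin{proof}
For each $i$, the sum of $b_i/\gamma$ over all powers of two $\gamma\ge b_i/A$ is at most $2A$.
\end{proof}

\begin{lemma}\label{lem:scales}
Let $X\subseteq\R$ be finite. For every power of two $\sigma$, let $P_\sigma$ be a set of real numbers whose pairwise distances are $\gtrsim\sigma$. Suppose that each element of $P_\sigma$ lies within $O(\sigma)$ of two points of $X$ whose distance is $\gtrsim\sigma$. Then $\sum_\sigma|P_\sigma|\lesssim|X|$.
\end{lemma}
\begin{proof}
Consider the gaps between consecutive points of $X$. Assign to each element of $P_\sigma$ the gaps between its two points. These gaps have total length $\asymp\sigma$, and each gap is assigned to $O(1)$ elements of $P_\sigma$. Apply Lemma~\ref{lem:charge} to the lengths of the gaps.
\end{proof}

Call a dyadic interval $I$ \emph{active for $X$} if both $I$ and $Z(I)$ meet $X$. By (\ref{eq:dyadic}), Lemma~\ref{lem:scales} applies to the left endpoints of the active intervals, so there are $O(|X|)$ of them.

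A \emph{path} is a finite sequence $I,\hat I,\hat{\hat I},\dots$ of dyadic intervals in which $I$ meets $B$. Its $w_0$-weight and $w_1$-weight are the sums of the weights of its members.

\begin{lemma}\label{lem:marks}
Let $w\in\{w_0,w_1\}$. There is a set of $O(m)$ pairs $(I,\gamma)$, called \emph{$w$-marks}, in which $I$ is a dyadic interval and $\gamma$ is a power of two, with the following property. For every path of $w$-weight $W>0$ there is a $w$-mark $(I,\gamma)$ with $I$ on the path and $\gamma\le W<2\gamma$.
\end{lemma}
\begin{proof}
Only intervals that are active for $B$ contribute to the weight of a path, so we identify each path with its set of active members. Fix $\gamma$ and consider the paths with weight in $[\gamma,2\gamma)$. Select one whose largest member $I$ is as short as possible, create the mark $(I,\gamma)$, discard all paths containing $I$, and repeat. A remaining path that meets the selected one must contain $I$, so the selected paths are pairwise disjoint. Their number $n_\gamma$ therefore satisfies $\gamma n_\gamma\le\sum w(I)$, where the sum is over active intervals with $w(I)<2\gamma$. There are $O(m)$ active intervals, and Lemma~\ref{lem:charge} applies.
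\end{proof}

We also need an analogue of Lemma~\ref{lem:scales} in which lengths are replaced by moments.

\begin{lemma}\label{lem:moments}
Let $X\subseteq\R$ be finite. Consider a list of triples $(x,x',\gamma)$, where $x<x'$ lie in $X$ and $\gamma$ is a power of two, such that
\[
\Phi_x(x')\gtrsim\gamma\qquad\text{and}\qquad\Phi_x\big(x+4(x'-x)\big)\lesssim\gamma .
\]
Suppose that for each $\gamma$, every real number lies in $[x,x']$ for only $O(1)$ entries of the list with third coordinate $\gamma$. Then the list has length $O(|X|)$.
\end{lemma}
\begin{proof}
The nonempty sets $I\cap X$ with $I$ dyadic are pairwise nested or disjoint, so there are fewer than $2|X|$ of them. The dyadic intervals giving the same set are totally ordered by inclusion. Cut each of these ordered families directly above each member that is active for $X$. This divides the dyadic intervals meeting $X$ into $O(|X|)$ groups, each of finite total $w_1$-weight.

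Given a triple $(x,x',\gamma)$, let $I$ be the dyadic interval with $x\in I$ and $x'\in Z(I)$. Since $I$ is active, the dyadic intervals $J$ with $x\in J\subseteq I$ form a union of groups, which we assign to the triple. Their zones partition $(x,e(\hat I)]$, and $x'\le e(\hat I)\le x+4(x'-x)$. By (\ref{eq:weight}), the assigned groups have total weight $\asymp\gamma$. Each of their members $J$ has $e(J)\in[x,x']$, so for each $\gamma$ a group is assigned to $O(1)$ triples. Apply Lemma~\ref{lem:charge} to the weights of the groups.
\end{proof}

\section{Stretched Chains}\label{sec:chains}

We now make the three patterns of Example~\ref{ex:types} precise.

\begin{definition}
Let $K\subseteq\R^2$ be convex. Consider numbers $y_0<a<y_1<\dots<y_{10}$ with $a\in B$ and $(y_i,g(y_i))\in K$ for all $i$. For $1\le i\le9$ put
\[
s_i=\mu(y_i,y_{i+1}]\qquad\text{and}\qquad\phi_i=\Phi_a(y_{i+1})-\Phi_a(y_i).
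\]
These numbers form a \emph{stretched chain} for $K$ if $s_i>0$ and $y_{i+1}-a\ge q(y_i-a)$ for $1\le i\le9$, and one of the following conditions holds for all $1\le i\le8$:
\begin{enumerate}
\item[(I)] $s_{i+1}\ge qs_i$;
\item[(II)] $\phi_{i+1}\le\phi_i/q$;
\item[(III)] $s_{i+1}\le s_i/q$ and $\Phi_a(y_{i+1})\ge q\,\Phi_a(y_i)$.
\end{enumerate}
We call this condition the \emph{type} of the chain, and we always write $z=y_9$.
\end{definition}

\begin{lemma}\label{lem:chain}
There is a number $k_0$, depending only on $q$, such that the following holds. If a convex set $K$ meets the relative interiors of $k_0$ edges of the graph of $g$, then $K$ has a stretched chain, possibly after both $K$ and the graph are reflected in the vertical axis.
\end{lemma}
\begin{proof}
Choose one point of $K$ in the relative interior of each of these edges. By Lemma~\ref{lem:universal}, after reflecting if necessary, their first coordinates contain a long $2q$-expanding sequence $t_0<t_1<\cdots$. Any two terms are separated by a breakpoint, so the sequences $g'(t_i)$ and $\Phi_{t_0}(t_i)$ are strictly increasing. Two more applications of Lemma~\ref{lem:universal} give twelve terms $y_0<\bar y<y_1<\dots<y_{10}$, all larger than $t_0$, along which each of $g'$ and $\Phi_{t_0}$ is $2q$-expanding or $2q$-contracting.

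Choose $a\in B\cap(y_0,\bar y)$. Then $y_{i+1}-a\ge y_{i+1}-y_i\ge q(y_i-a)$ for $i\ge1$. For $t\ge y_1$ we have $t-a\ge y_1-\bar y\ge a-t_0$, and so $t-a\le t-t_0\le2(t-a)$. Hence $\phi_i$ lies between $\Phi_{t_0}(y_{i+1})-\Phi_{t_0}(y_i)$ and half of this number. If $g'$ is expanding we obtain type (I), and if $\Phi_{t_0}$ is contracting we obtain type (II). Otherwise $g'$ is contracting and
\[
\Phi_a(y_{i+1})\ge\phi_i\ge q\big(\Phi_{t_0}(y_i)-\Phi_{t_0}(y_0)\big)\ge q\,\Phi_a(y_i),
\]
which gives type (III).
\end{proof}

Our net will be a union of \emph{ladders}, which are sets of the form
\[
\Lambda(\tau,\gamma)=\big\{\big(\tau,\,g(\tau)+j\gamma/M\big)\ \big|\ j=0,1,\dots,M^2\big\}.
\]
To test whether $K$ meets a ladder, we fix a stretched chain for $K$ and define
\[
H_\tau(E)=\int_E\big(\min(t,\tau)-a\big)\,d\mu(t)\qquad\text{for }\tau>a\text{ and }E\subseteq(a,z].
\]
As a function of $\tau$, the quantity $H_\tau(E)$ is nondecreasing, while $H_\tau(E)/(\tau-a)$ is nonincreasing.

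\begin{lemma}\label{lem:ladder}
Let $1\le i\le8$ and $\tau\in[y_i,y_{i+1}]$. Put $E=(y_i,y_{i+1}]$ and $E'=(a,z]\setminus E$. If $H_\tau(E)\le M\gamma$ and $H_\tau(E')\ge2\gamma/M$, then $K$ meets $\Lambda(\tau,\gamma)$.
\end{lemma}
\begin{proof}
For $l\le\tau\le r$ with $l<r$, the chord of the graph of $g$ over $[l,r]$ passes above $(\tau,g(\tau))$ at height
\[
h(l,r)=\int_{(l,r]}\frac{(\min(t,\tau)-l)\,(r-\max(t,\tau))}{r-l}\,d\mu(t).
\]
The integrand does not decrease when $l$ decreases or $r$ increases. For $(l,r)=(y_i,y_{i+1})$ it is at most $\min(t,\tau)-a$. For $(l,r)=(y_0,y_{10})$ and $t\in(a,z]$ it is at least its value for $(l,r)=(a,y_{10})$, and this is at least $(\min(t,\tau)-a)/2$ because $y_{10}-a\ge2(z-a)$. Therefore
\[
0\le h(y_i,y_{i+1})\le H_\tau(E)\le M\gamma\qquad\text{and}\qquad h(y_0,y_{10})-h(y_i,y_{i+1})\ge\tfrac12H_\tau(E')\ge\gamma/M.
\]
Both chords lie in $K$, and the vertical segment between them at $\tau$ contains a point of the ladder.
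\end{proof}

Since $M$ is large, it will suffice below to check that $H_\tau(E)\lesssim\gamma\lesssim H_\tau(E')$. Let $N_1$ be the union of the ladders
\[
\Lambda\big(e(I),\sigma|I|\big)\ \text{ for all $w_0$-marks }(I,\sigma)\qquad\text{and}\qquad\Lambda\big(e(\hat I),\gamma\big)\ \text{ for all $w_1$-marks }(I,\gamma).
\]
By Lemma~\ref{lem:marks}, the set $N_1$ consists of $O(m)$ ladders.

\begin{lemma}\label{lem:easy}
If $K$ has a stretched chain of type (I) or (II), then $K$ meets $N_1$.
\end{lemma}
\begin{proof}
Consider the path of dyadic intervals that contain $a$ and whose zones meet $(y_2,y_3]$. By (\ref{eq:dyadic}), the closures of these zones lie in $[y_1,y_4]$.

In type (I), the $w_0$-weight of the path lies between $s_2$ and $s_1+s_2+s_3\le2s_3$. So the path carries a $w_0$-mark $(I,\sigma)$ with $s_2\lesssim\sigma\lesssim s_3$. The point $\tau=e(I)$ lies in $[y_1,y_3]$, and we apply Lemma~\ref{lem:ladder} with $i\in\{1,2\}$. Indeed,
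\[
H_\tau(E)\le(\tau-a)s_2\lesssim\sigma|I|\lesssim(\tau-a)s_3\le H_\tau(E').
\]

In type (II), the $w_1$-weight of the path lies between $\phi_2/4$ and $\phi_1+\phi_2+\phi_3\le2\phi_1$. So the path carries a $w_1$-mark $(I,\gamma)$ with $\phi_2\lesssim\gamma\lesssim\phi_1$. The point $\tau=e(\hat I)$ lies in $[y_2,y_4]$. Lemma~\ref{lem:ladder} applies with $i\in\{2,3\}$, because $H_\tau(E)\le\phi_2$ and $H_\tau(E')\ge\phi_1$.
\end{proof}

In type (III), we look for a grid point at which the moment on the left balances the mass on the right.

\begin{definition}\label{def:valley}
A \emph{valley} of a stretched chain for $K$ is a pair $(I,\gamma)$, where $I$ is a dyadic interval containing $a$ and $\gamma$ is a power of two, such that the point $v=e(I)$ satisfies
\[
\gamma\le\Phi_a(v)<2\gamma,\qquad \tfrac19\,\Phi_a(v)\le(v-a)\,\mu(v,z]\le9\,\Phi_a(v),\qquad K\cap\Lambda(v,\gamma)\ne\emptyset.
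\]
We call $v$ the \emph{position} of the valley and $\Lambda(v,\gamma)$ its ladder.
\end{definition}

\begin{lemma}\label{lem:valley}
Suppose that $K$ misses $N_1$ and has a stretched chain of type (III). Then for each $2\le i\le7$ the chain has a valley whose position lies in $(y_{i-1},y_{i+1})$.
\end{lemma}
\begin{proof}
Put $y=y_i$, $\phi=\Phi_a(y)$, and $s=\mu(y,z]$. Then $\phi>0$ and $s_i\le s\le2s_i$. We consider two cases.

First suppose that $(y-a)s\le\phi$. For $\tau\ge y$ let $F(\tau)=H_\tau((y,z])$. This function is nondecreasing, with $F(y)\le\phi$ and $F(y_{i+1})\ge\phi_i\ge(q-1)\phi$. Let $v$ be the first grid point of $a$ after $y$ with $F(v)\ge2\phi$. At the larger of $y$ and the preceding grid point we have $F<2\phi$, so $F(v)\le8\phi$. In particular $v<y_{i+1}$. For $\tau\in[y,v]$ and $E=(y_i,y_{i+1}]$ we have $H_\tau(E)\le8\phi$ and $H_\tau(E')\ge\phi$. Thus $K$ meets $\Lambda(\tau,\gamma)$ whenever $\tau\in[y,v]$ and $\gamma\asymp\phi$. Now write
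\[
F(v)=\big(\Phi_a(v)-\phi\big)+(v-a)\,\mu(v,z].
\]
If the first term were at least $\phi$, then the dyadic intervals containing $a$ whose zones meet $(y,v]$ would form a path of $w_1$-weight between $\phi/4$ and $9\phi$. It would carry a $w_1$-mark $(J,\gamma)$ with $\gamma\asymp\phi$ and $e(\hat J)\in[y,v]$, and $K$ would meet $N_1$. So the second term lies in $[\phi,8\phi]$. Since $\Phi_a(v)\in[\phi,9\phi]$, the point $v$ is the position of a valley.

Now suppose that $(y-a)s>\phi$. For $a<\tau\le y$ let
\[
F(\tau)=\frac{H_\tau((a,y])}{\tau-a}=\frac{\Phi_a(\tau)}{\tau-a}+\mu(\tau,y].
\]
This function is nonincreasing, with $F(y)<s$ and $F(y_{i-1})\ge s_{i-1}\ge qs/2$. Let $v$ be the last grid point of $a$ before $y$ with $F(v)\ge2s$. At the smaller of $y$ and the next grid point we have $F<2s$, so $F(v)\le8s$. In particular $v>y_{i-1}$. For $\tau\in[v,y]$ and $E=(y_{i-1},y_i]$ we have $H_\tau(E)\le8(\tau-a)s$ and $H_\tau(E')\ge(\tau-a)s$. Thus $K$ meets $\Lambda(\tau,\gamma)$ whenever $\tau\in[v,y]$ and $\gamma\asymp(\tau-a)s$.

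If $\mu(v,y]$ were at least $s$, then the dyadic intervals containing $a$ whose zones meet $(v,y]$ would form a path of $w_0$-weight between $s$ and $\mu(v,z]\le9s$. It would carry a $w_0$-mark $(J,\sigma)$ with $\sigma\asymp s$ and $e(J)\in[v,y]$, and $K$ would meet $N_1$. So $\Phi_a(v)/(v-a)$ lies in $[s,8s]$. Since $\mu(v,z]\in[s,9s]$, the point $v$ is again the position of a valley.
\end{proof}

\section{A Net of Linear Size}\label{sec:net}

It remains to pierce the convex sets to which Lemma~\ref{lem:valley} applies.

\begin{theorem}\label{thm:valleys}
There is a union $N_2$ of $O(m)$ ladders that meets every convex set which misses $N_1$ and has a stretched chain of type (III).
\end{theorem}

We prove this through a sequence of claims, and then derive the two theorems from the introduction.\bigskip

\noindent\textbf{Profiles.}
For each such convex set fix a chain of type (III). Use Lemma~\ref{lem:valley} to choose a \emph{first valley} $(I,\gamma)$ with position $v\in(y_1,y_3)$, and a \emph{second valley} $(I',\gamma')$ with position $v'\in(y_6,y_8)$. Put
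\[
u=y_4,\qquad\rho=|I|,\qquad\sigma=\gamma/\rho,\qquad\rho'=|I'|,\qquad\sigma'=\gamma'/\rho'.
\]
We call these data, together with $a$ and $z$, a \emph{profile}. The data of a profile $S$ are written $a_S$, $v_S$, and so on. Every profile satisfies the following.
\begin{enumerate}
\item[(P1)] $a<v<u<v'$ and $a+8\rho'\le z$.
\item[(P2)] $\gamma\le\Phi_a(v)<2\gamma$ and $\mu(v,z]\asymp\sigma$. Likewise $\gamma'\le\Phi_a(v')<2\gamma'$ and $\mu(v',z]\asymp\sigma'$.
\item[(P3)] $\sigma'\ll\sigma$, and $\gamma\ll\Phi_a(u)$, and $\Phi_a(u)+(u-a)\,\mu(u,z]\ll\gamma'$.
\end{enumerate}
The first two are immediate from the definitions. For (P3), note that $\mu(v',z]\le2s_6\ll s_3\le\mu(v,z]$, that $\Phi_a(v)\le\Phi_a(y_3)\ll\Phi_a(u)$, and that
\[
\Phi_a(u)+(u-a)\,\mu(u,z]\le\Phi_a(y_4)+2\phi_4\le2\Phi_a(y_5)\ll\Phi_a(y_6)\le\Phi_a(v').
\]
Our goal is to select $O(m)$ valleys that include at least one valley of every profile.\bigskip

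\noindent\textbf{Labels.}
We give each profile two labels. The dyadic intervals $J$ with $a\in J\subsetneq I$ have total $w_1$-weight $W\asymp\gamma$, by (\ref{eq:weight}) and (P2). Let $J_0$ be the smallest one such that those contained in $J_0$ have total weight at least $W/2$. Those containing $J_0$ form a path of weight between $W/2$ and $W$. Choose a $w_1$-mark $(J,\tilde\gamma)$ on this path with $\tilde\gamma\asymp\gamma$. The \emph{left label} of the profile is $(J,\gamma)$. By construction,
\begin{equation}\label{eq:label}
a\in J,\qquad e(\hat J)\le v,\qquad\Phi_a\big(e(\hat J)\big)\gtrsim\gamma.
\end{equation}
The \emph{right label} of the profile is the dyadic interval $Q$ of length $\sigma'/4$ that contains the slope $g'(v')$.\bigskip

\noindent\textbf{Claim 1:} There are $O(m)$ different labels.\smallskip

\noindent\textbf{Proof of Claim 1:}
Each $w_1$-mark gives rise to $O(1)$ left labels. The left endpoint of a right label lies within $O(\sigma')$ of $g'(v')$ and $g'(z)$, and the distance between these two slopes is $\asymp\sigma'$ by (P2). Since $g'$ takes at most $m+1$ values, Lemma~\ref{lem:scales} bounds the number of right labels.\bigskip

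\noindent\textbf{Claim 2:} If profiles $S$ and $T$ have the same left label, then $a_S<v_T<u_S$ and $\mu(a_S,v_T]\gtrsim\sigma_T$.\smallskip

\noindent\textbf{Proof of Claim 2:}
Let the label be $(J,\gamma)$. By (\ref{eq:label}) we have $a_S<e(\hat J)\le v_T$, and hence
\[
\mu(a_S,v_T]\ge\frac{\Phi_{a_S}(e(\hat J))}{4|J|}\gtrsim\frac{\gamma}{\rho_T}=\sigma_T.
\]
Both $a_S$ and $a_T$ lie in $J$, so $t-a_T\ge(t-a_S)/2$ for all $t\ge e(J)$. If $v_T\ge u_S$, it follows from (P3) that $\Phi_{a_T}(v_T)\ge\frac12\big(\Phi_{a_S}(u_S)-\Phi_{a_S}(v_S)\big)\gg\gamma$. This contradicts (P2).\bigskip

\noindent\textbf{Rich families.}
Call a nonempty family of profiles \emph{rich} if every left label in it occurs with at least $D$ different first valleys, and every right label in it occurs with at least $D$ different second valleys. We will show that no family is rich. Suppose for contradiction that $\mathcal F$ is. By keeping only $D$ witnesses for each label, we may assume that $\mathcal F$ is finite.

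To each profile in $\mathcal F$ attach the intervals
\[
L=[a,u]\qquad\text{and}\qquad R=\big[\inf Q,\ \inf Q+2|Q|\big].
\]
Note that $L$ is an interval of first coordinates, whereas $R$ is an interval of slopes. Let $\ell$ be the largest number of pairwise disjoint intervals $L$, and let $r$ be the largest number of pairwise disjoint intervals $R$. Packing and piercing numbers agree for a finite family of intervals. So there is a set $X$ of $\ell$ points that meets every $L$, and a set $Y$ of $r$ points that meets every $R$.\bigskip

\noindent\textbf{Claim 3:} $D\ell\lesssim\ell+r$.\smallskip

\noindent\textbf{Proof of Claim 3:}
Choose $\ell$ profiles whose intervals $L$ are pairwise disjoint. Let $S$ be one of them, with left label $(J,\gamma)$. Choose $D$ profiles with this left label and different first valleys, and call them the \emph{companions} of $S$. The intervals $I_T$ of the companions $T$ all contain $J$. Hence the numbers $\rho_T$ are distinct powers of two, and so are the numbers $\sigma_T$.

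Let $a^*$ and $v^*$ be the values of $a$ and $v$ for the companion with the largest $\rho$. Since $a^*\in I_T$, we have $\rho_T<v_T-a^*$ for every companion $T$. Therefore
\begin{equation}\label{eq:few}
\sum_T\frac{\mu(v_T,v^*]}{\sigma_T}=\frac1\gamma\int_{(a^*,v^*]}\ \sum_{T:\,v_T<t}\rho_T\,d\mu(t)\le\frac{2\,\Phi_{a^*}(v^*)}{\gamma}\le4.
\end{equation}
For each companion put $p_T=g'(v_T)$ and choose $\eta_T\in Y\cap R_T$. By (P2) we have $g'(z_T)-p_T\asymp\sigma_T$ and $|\eta_T-g'(z_T)|\lesssim\sigma'_T$. As $\sigma'_T\ll\sigma_T$, this gives $\eta_T-p_T\asymp\sigma_T$. By (\ref{eq:few}), all but $O(1)$ companions of $S$ then satisfy
\[
0\le g'(v^*)-p_T\le(\eta_T-p_T)/2.
\]
Discard the others.

Form $Y^+$ by adding to $Y$ the slope $g'(v^*)$ for each of the $\ell$ chosen profiles. For every remaining companion $T$, the number $p_T$ lies within $O(\sigma_T)$ of two points of $Y^+$ whose distance is $\gtrsim\sigma_T$. Two companions $T$ and $\tilde T$ with the same value of $\sigma$ belong to different chosen profiles $S$ and $\tilde S$, say with $u_S<a_{\tilde S}$. Claim 2 gives $v_T<a_{\tilde S}<v_{\tilde T}$ and
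\[
p_{\tilde T}-p_T\ge\mu(a_{\tilde S},v_{\tilde T}]\gtrsim\sigma.
\]
Lemma~\ref{lem:scales} now yields $(D-O(1))\,\ell\lesssim|Y^+|\le\ell+r$, and the claim follows.\bigskip

For the next two claims, choose $r$ right labels whose intervals $R$ are pairwise disjoint. For each of them choose $D$ profiles with that label and different second valleys. Let $\mathcal G$ be the resulting family of $Dr$ profiles.\bigskip

\noindent\textbf{Claim 4:} For every $p\in\R$ and every power of two $\gamma'$, only $O(1)$ profiles $T\in\mathcal G$ have $\gamma'_T=\gamma'$ and $p\in[a_T,v'_T]$.\smallskip

\noindent\textbf{Proof of Claim 4:}
Such profiles with a common right label have the same $\rho'$, and their intervals $I'$ are distinct and meet $[p-2\rho',p]$. So there are at most three for each label, and it suffices to bound the number of labels. Take one such profile for each label, and number them $1,\dots,n$ from left to right according to their intervals $R$. Each slope $g'(v'_i)$ lies in the left half of its interval $R$. Hence $v'_1<\dots<v'_n$ and
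\begin{equation}\label{eq:mass}
\mu(v'_i,v'_{i+1}]\ge\frac{\sigma'_i}{4}=\frac{\gamma'}{4\rho'_i}\qquad\text{for }i<n.
\end{equation}
Call $i$ \emph{far} if $v'_i-p\ge\rho'_i/4$, and \emph{near} otherwise. Since $a_n\le p$, inequality (\ref{eq:mass}) shows that each far index $i<n$ contributes at least $\gamma'/16$ to $\Phi_{a_n}(v'_n)<2\gamma'$. So there are $O(1)$ far indices.

If there are near indices, let $h$ be one with $\rho'_h$ as large as possible. Then $v'_i\in[p,p+\rho'_h/4]$ for every near $i$. Moreover $p-a_h\ge3\rho'_h/4$ by (\ref{eq:dyadic}), and $p+\rho'_h/4\le z_h$ by (P1). Thus
\[
\mu\big(p,\,p+\rho'_h/4\big]\le\frac{\Phi_{a_h}(v'_h)}{3\rho'_h/4}+\mu(v'_h,z_h]\lesssim\sigma'_h.
\]
By (\ref{eq:mass}), each near index except the last contributes at least $\sigma'_h/4$ to the left side. So there are also $O(1)$ near indices.\bigskip

\noindent\textbf{Claim 5:} $Dr\lesssim\ell+r$.\smallskip

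\noindent\textbf{Proof of Claim 5:}
For each chosen label $Q$, let $x_Q$ be the smallest value of $v'$ among its profiles in $\mathcal G$. Form $X^+$ by adding these $r$ numbers to $X$. Consider a profile in $\mathcal G$ with right label $Q$, and choose $x\in X\cap[a,u]$. We will check that the triples $(x,x_Q,\gamma')$ satisfy the hypotheses of Lemma~\ref{lem:moments} for the set $X^+$.

Both $g'(x_Q)$ and $g'(v')$ lie in $Q$, so $\mu(x_Q,v']\le\sigma'/4$. Since $v'-a\le2\rho'$, we obtain
\[
\Phi_a(x_Q)\ge\Phi_a(v')-2\rho'\cdot\sigma'/4\ge\gamma'/2.
\]
By (P3) it follows that $x_Q>u\ge x$, and that
\[
\Phi_x(x_Q)\ge\Phi_u(x_Q)\ge\Phi_a(x_Q)-\Phi_a(u)-(u-a)\,\mu(u,z]\gtrsim\gamma'.
\]
On the other hand $x+4(x_Q-x)\le a+8\rho'\le z$, so (P2) gives
\[
\Phi_x\big(x+4(x_Q-x)\big)\le\Phi_a(v')+8\rho'\,\mu(v',z]\lesssim\gamma'.
\]
Finally $[x,x_Q]\subseteq[a,v']$, so Claim 4 provides the required bound on overlaps. Lemma~\ref{lem:moments} gives $Dr\lesssim|X^+|\le\ell+r$.\bigskip

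\noindent\textbf{Summary.}
Adding Claims 3 and 5 gives $D(\ell+r)\lesssim\ell+r$. This is false when $D$ is a sufficiently large constant, so no family is rich.

Now start with the family of all profiles. As long as it is nonempty, some left label occurs with fewer than $D$ first valleys, or some right label occurs with fewer than $D$ second valleys. Add the ladders of those valleys to $N_2$, and delete all profiles with that label. By Claim 1 this process ends after $O(m)$ steps. At the end $N_2$ contains the ladder of a valley of every profile, and the corresponding convex set meets this ladder by Definition~\ref{def:valley}. This proves Theorem~\ref{thm:valleys}.

\begin{restatetheorem}{\ref{thm:polygon}}
There is an absolute constant $k$ with the following property. For every convex polygon with $m$ edges, there is a set of $O(m)$ points that meets every convex set intersecting at least $k$ of the edges.
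\end{restatetheorem}
\begin{proof}
Let $k=2k_0$, with $k_0\ge2$ as in Lemma~\ref{lem:chain}. Rotate the polygon so that no edge is vertical. Its lower boundary extends to the graph of a convex piecewise linear function $g$ with at most $m$ breakpoints, for which we form $N_1\cup N_2$. Do the same for the three images of the polygon under reflection in one or both coordinate axes, and reflect the resulting points back. Together with the vertices of the polygon, this gives $O(m)$ points.

Suppose that a convex set meets $k$ edges and contains no vertex. Then it meets the relative interiors of $k_0$ edges of the lower boundary, or of $k_0$ edges of the upper boundary. By Lemma~\ref{lem:chain}, it has a stretched chain in one of the four reflected pictures. By Lemma~\ref{lem:easy} and Theorem~\ref{thm:valleys}, it contains one of our points.
\end{proof}

The last step is the standard division into blocks, as in~\cite{aknss}.

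\begin{restatetheorem}{\ref{thm:net}}
For every $0<\eps\le1$, every finite set in convex position in $\R^2$ has a weak $\eps$-net of size $O(1/\eps)$.
\end{restatetheorem}
\begin{proof}
Let $P$ consist of $n$ points in convex position. If $\eps n<k$, then $P$ itself is a net of size less than $k/\eps$. Otherwise put $b=\lfloor\eps n/k\rfloor$, and divide $P$ in cyclic order into $m=\lceil n/b\rceil$ blocks of at most $b$ consecutive points. Then $k\le m\le2k/\eps+1$. Apply Theorem~\ref{thm:polygon} to the polygon whose vertices are the first points of the blocks.

A convex set $K$ containing at least $\eps n$ points of $P$ meets at least $k$ blocks. A segment from a point of one block to a point of any other block meets the edge that joins the first point of the former block to the first point of the next block. So $K$ meets at least $k$ edges, and it contains one of the $O(m)$ points provided by Theorem~\ref{thm:polygon}.
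\end{proof}

\section{Concluding Remarks and Questions}

Theorem~\ref{thm:net} extends to sets that are made of a bounded number of convex pieces.

\begin{corollary}
If a finite set $P\subseteq\R^2$ can be partitioned into $h$ parts, each collinear or in convex position, then $P$ has a weak $\eps$-net of size $O(h/\eps)$. In particular, finite subsets of a plane algebraic curve of fixed degree have weak $\eps$-nets of size $O(1/\eps)$.
\end{corollary}
\begin{proof}
A convex set containing an $\eps$-fraction of $P$ contains an $\eps$-fraction of some part. Collinear sets have nets of size $O(1/\eps)$, so we may take the union of nets for the parts. An algebraic curve of fixed degree splits into boundedly many lines, points, and strictly convex arcs: remove its linear components, and cut the rest at singular points, inflection points, and points with vertical tangent.
\end{proof}

A curve in $\R^d$ is \emph{convex} if it meets every hyperplane at most $d$ times. For every $d\ge3$, Bukh, Matou\v{s}ek, and Nivasch~\cite{bmn} found sets on convex curves whose weak $\eps$-nets must have size superlinear in $1/\eps$. Together with Theorem~\ref{thm:net}, this determines the dimensions in which a linear bound holds.

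\begin{corollary}
Finite subsets of convex curves in $\R^d$ always have weak $\eps$-nets of size $O(1/\eps)$ if and only if $d\le2$.
\end{corollary}

Our constant $k$ comes from Ramsey's theorem, and we have made no attempt to optimize it. For convex curves in higher dimensions a constant $k$ cannot suffice, and the known upper and lower bounds involve different functions of $\alpha(1/\eps)$~\cite{aknss,bmn}. This suggests the following questions.

\begin{enumerate}
\item What is the smallest $k$ for which Theorem~\ref{thm:polygon} holds?
\item What is the best constant in Theorem~\ref{thm:net} as $\eps\to0$?
\item Does every finite subset of a convex curve in $\R^3$ have a weak $\eps$-net of size $O(\eps^{-1}\alpha(\eps^{-1}))$, matching the lower bound in~\cite{bmn}?
\end{enumerate}

\end{document}
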